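\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\title{A note on steady breathers and eternal solutions\\ of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Perelman \cite{P} ruled out nontrivial breathers on closed manifolds, and Y. Zhang \cite{Z} ruled out noncompact shrinking ones with bounded curvature. We turn to the steady case. In every dimension, a complete steady breather with bounded and nonnegative complex sectional curvature is a steady gradient soliton. Periodicity cannot be dropped: for every $n\geq3$ we construct complete eternal solutions on $\R^n$, with bounded and positive curvature operator, that are not solitons. Thus Hamilton's theorem on eternal solutions \cite{He} fails without the hypothesis that the scalar curvature attains its maximum.

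\section{Introduction}

A no breather theorem says that an orbit of the Ricci flow which closes up, modulo diffeomorphisms and scaling, is in fact stationary. All manifolds below are connected.

\begin{definition}
A Ricci flow $(M,g(t))_{t\in[t_1,t_2]}$ is a breather if $\alpha g(t_1)=\phi^*g(t_2)$ for a constant $\alpha>0$ and a diffeomorphism $\phi$. It is shrinking for $\alpha<1$, steady for $\alpha=1$, and expanding for $\alpha>1$.
\end{definition}

\begin{definition}
A complete metric $g$ is a steady soliton if $2\Ric+\mathcal{L}_Xg=0$ for a vector field $X$, and a steady gradient soliton if one can take $X=\nabla f$. Its canonical form is the Ricci flow $\phi_t^*g$, where $\phi_t$ is the flow of $X$.
\end{definition}

Noncompact shrinking breathers were studied by Q. S. Zhang \cite{QZ}, Lu and Zheng \cite{LZ}, and Y. Zhang \cite{Z}. Cheng and Y. Zhang \cite{CZ1} then showed that they are gradient solitons if the Ricci curvature is bounded from below. Nontrivial expanding breathers exist, by Topping \cite{T} and L. Chen \cite{LC}, but Cheng and Y. Zhang \cite{CZ2} excluded them under the \emph{weak PIC2} condition. This condition means that the complex sectional curvature is nonnegative. It follows from $\Rm\geq0$, and it implies $\sec\geq 0$.

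In the steady case Perelman's $\mathcal F$ functional is generally infinite, even on solitons, as noted in \cite{CZ2}. A steady breather extends to an \emph{eternal} solution, that is, one defined for all $t\in\R$. The basic rigidity result for these is due to Hamilton \cite{He}, and was extended to weak PIC2 by Brendle \cite{B1}.

\begin{theorem}[Hamilton]\label{ham}
A complete, simply connected eternal solution with uniformly bounded curvature and positive curvature operator is a steady gradient soliton, provided that $R$ attains its supremum over space-time.
\end{theorem}

The last hypothesis is superfluous on surfaces (Daskalopoulos and Sesum \cite{DS}, Chu \cite{Chu}) and for $\kappa$-noncollapsed solutions in dimension three (Brendle \cite{B2}). There are two natural questions. Can it be replaced by periodicity? Can it be removed altogether? We answer both.

\begin{theorem}[No steady breather theorem]\label{A}
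A complete steady breather with bounded curvature that satisfies the weak PIC2 condition is the canonical form of a steady gradient soliton.
\end{theorem}

\begin{theorem}[Eternal solutions need not be solitons]\label{B}
For every $n\geq3$ there are infinitely many complete eternal solutions on $\R^n$, distinct up to scaling, time translation and diffeomorphism, which have uniformly bounded curvature and positive curvature operator, and which are neither steady solitons nor steady breathers. They are invariant under $O(n-2)\times O(2)$.
\end{theorem}

To our knowledge these are the first such examples, also for $n=3$. For mean curvature flow, convex eternal solutions that do not translate were found by Bourni, Langford and Tinaglia \cite{BLT}. We borrow from them the picture of a thin solution over a convex body with moving faces. Related thin Ricci flows are the flying wing solitons of Lai \cite{Lai} and the compact ancient solutions of \cite{BBLL}.

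Theorem \ref{A} comes from a space-time splitting theorem, Theorem \ref{split}, which decides exactly when a weakly PIC2 eternal solution of bounded curvature is a soliton. We make no claim about steady breathers without a sign condition on the curvature. Section 2 collects the tools. Theorem \ref{A} is proved in section 3, and Theorem \ref{B} in section 4.

\section{The $\mathcal{L}_0$-geometry and other preliminaries}

Let $(M,g(t))$ be a complete Ricci flow with bounded curvature and $R\geq 0$. We use the steady version of Perelman's $\mathcal L$-functional (see Lott \cite{Lo}):
\[
\mathcal L_0(\gamma):=\int_{t_1}^{t_2}\big(R(\gamma(t),t)+|\dot\gamma|^2_{g(t)}\big)\,dt,
\qquad L(x,t_1;y,t_2):=\inf_\gamma\mathcal L_0(\gamma),
\]
where $\gamma$ runs from $(x,t_1)$ to $(y,t_2)$. The infimum is attained by a smooth curve. The function $L$ is continuous and nonnegative, and it satisfies the triangle inequality for increasing times.

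With the sign of $\Rm(V,W,V,W)$ being that of the sectional curvature, put
\begin{align*}
Z(V,W):={}&\big(\partial_t\Ric-\tfrac12\nabla^2R\big)(W,W)+|\Ric(W)|^2\\
&+2(\nabla_V\Ric)(W,W)-2(\nabla_W\Ric)(V,W)+\Rm(V,W,V,W).
\end{align*}

\begin{theorem}[Hamilton \cite{Hh}, Brendle \cite{B1}]\label{harnack}
If the flow is weakly PIC2 and is defined for $t>0$, then $Z(V,W)+\frac1{2t}\Ric(W,W)\geq0$, and $tR(x,t)$ is nondecreasing in $t$. If the flow is ancient, then $Z\geq0$.
\end{theorem}

The next lemma adapts the computation in \cite[\S7]{P}.

\begin{lemma}\label{hess}
On a weakly PIC2 eternal solution let $F^+=L(\cdot,0;q,T)$ and $F^-=L(p,-T;\cdot,0)$. Along each unit speed geodesic $c$ of $g(0)$, in the sense of distributions,
\[
(F^\pm\circ c)''\leq\frac2T\mp2\Ric(\dot c,\dot c).
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimizer and $V=\dot\gamma$. Consider a variation with variation field $Y$ whose endpoints are fixed or move along geodesics. The second variation of $\mathcal L_0$ is
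\[
\int\Big(\nabla^2R(Y,Y)-2\Rm(V,Y,V,Y)+2|\nabla_VY|^2+4(\nabla_Y\Ric)(Y,V)-2(\nabla_V\Ric)(Y,Y)\Big)dt.
\]
Take $Y=a(t)W$, where $\nabla_VW=\Ric(W)$ and $W(0)=\dot c$, so that $|W|\equiv1$. Since
\[
\tfrac{d}{dt}\Ric(W,W)=(\partial_t\Ric+\nabla_V\Ric)(W,W)+2|\Ric(W)|^2,
\]
the second variation equals
\[
2\Big[a^2\Ric(W,W)\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\big(2\dot a^2-2a^2Z(V,W)\big)dt .
\]
Choose $a=1-|t|/T$ and use $Z\geq0$. This gives the inequality in the barrier sense, and hence in the sense of distributions.
\end{proof}

Section 4 uses the following known facts. In all of them the flow is complete, with bounded curvature and $\Rm\geq 0$. We write $\Box=\partial_t-\Delta$.

\begin{enumerate}
\item[(F1)] If all unit balls have volume at least $w>0$ for $t\in[0,T]$, then $R\leq C(1+t^{-1})$, and distances decrease at a rate of at most $C(1+t^{-1/2})$. Here $C=C(n,w)$ \cite[11.6 and 8.3]{P}.
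\item[(F2)] An ancient solution whose volume ratios have a uniform positive lower bound at all scales is flat \cite[11.4]{P}.
\item[(F3)] A nonflat ancient solution on a noncompact surface is, up to scaling, the cigar $dr^2+\tanh^2r\,d\theta^2$ \cite{Hf,DS,Chu}. This metric has $R=4\cosh^{-2}r$.
\item[(F4)] On an ancient solution the image of $\Rm$ is the holonomy algebra \cite{H4}. A splitting of the universal cover at one time is a splitting of the flow \cite{K2}.
\item[(F5)] Let $M$ be closed, and let $d\nu=K\,dg$ be the conjugate heat kernel measure based at $(x,t)$, taken at time $t-\sigma$. Then $\int|\nabla K|^2K^{-1}dg\leq\frac{n}{2\sigma}$ \cite[1.2]{P}. Every $1$-Lipschitz function $\varphi$ satisfies $\nu\{\varphi\leq\int\varphi\,d\nu-r\}\leq e^{-r^2/4\sigma}$ for $r>0$ \cite{HN}.
\end{enumerate}

\section{Proof of the no steady breather theorem}

The following result is modeled on Toponogov's splitting theorem. The role of a line is played by a broken $\mathcal L_0$-geodesic whose excess is sublinear.

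\begin{theorem}\label{split}
Let $(M,g(t))_{t\in\R}$ be a complete, weakly PIC2 eternal solution with bounded curvature, and fix $x_0\in M$. Then $g(t)$ is the canonical form of a steady gradient soliton if and only if there are $T_k\to\infty$ and $p_k,q_k\in M$ such that $L(x_0,0;q_k,T_k)=O(T_k)$ and
\begin{equation}\label{excess}
L(p_k,-T_k;x_0,0)+L(x_0,0;q_k,T_k)-L(p_k,-T_k;q_k,T_k)=o(T_k).
\end{equation}
\end{theorem}

\begin{proof}
On a steady gradient soliton, $R+|\nabla f|^2$ is a constant $\kappa$, and $f_t=f\circ\phi_t$ satisfies $\partial_tf_t=|\nabla f_t|^2$. Along any curve we therefore have
\[
R+|\dot\gamma|^2=\kappa-2\tfrac{d}{dt}f_t(\gamma(t))+|\dot\gamma+\nabla f_t|^2.
\]
So $\gamma(t)=\phi_{-t}(x_0)$ minimizes on every interval, with action $\kappa$ per unit time. Taking $p_k,q_k$ on this curve makes the excess zero.

For the converse, set $F_k^+=L(\cdot,0;q_k,T_k)$, $F_k^-=L(p_k,-T_k;\cdot,0)$, and
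\[
E_k=F_k^++F_k^--L(p_k,-T_k;q_k,T_k)\geq0.
\]
Suppose that a continuous function $h\geq0$ on $\R$ satisfies $h''\leq2A$. For each $s$ there is an $m$ with $0\leq h(s+r)\leq h(s)+mr+Ar^2$ for all $r$. Then $m^2\leq4Ah(s)$, and it follows that $\sqrt h$ is $\sqrt A$-Lipschitz.

We apply this along complete geodesics of $g(0)$. By Lemma \ref{hess} and $\Ric\geq0$, the function $(F_k^+)^{1/2}$ is $T_k^{-1/2}$-Lipschitz, and $E_k^{1/2}$ is $(2/T_k)^{1/2}$-Lipschitz. Since $F_k^+(x_0)=O(T_k)$, a subsequence of $F^+_k-F_k^+(x_0)$ converges locally uniformly to a locally Lipschitz function $2f$. Since $E_k(x_0)=o(T_k)$, we have $E_k-E_k(x_0)\to0$ locally uniformly. Hence $F_k^--F_k^-(x_0)\to-2f$. The two inequalities of Lemma \ref{hess} pass to the limit, and together they give
\[
(f\circ c)''=-\Ric(\dot c,\dot c)\quad\text{along every geodesic }c.
\]
If $f$ is differentiable at $x$, integrating this equation twice shows that $f\circ\exp_x$ is smooth. Such points are dense, so $f$ is smooth and $\Ric+\nabla^2f=0$ at $t=0$. By forward and backward uniqueness \cite{CZhu,K1}, $g(t)$ is the canonical form of this soliton.
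\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Translate time so that $g(0)=\phi^*g(T)$. Following \cite{LZ,Z}, we splice copies of the breather. This gives an eternal solution with $\phi^*g(t+T)=g(t)$ for all $t$. It is smooth because the equation determines all time derivatives from the metric. The map $(x,t)\mapsto(\phi(x),t+T)$ preserves $L$, so the numbers
\[
a_k:=L(x_0,0;\phi^k(x_0),kT)\geq0
\]
satisfy $a_{k+l}\leq a_k+a_l$. Therefore $a_k/k$ has a finite limit. Take $T_k=kT$, $p_k=\phi^{-k}(x_0)$ and $q_k=\phi^k(x_0)$. The left side of (\ref{excess}) is $2a_k-a_{2k}=o(k)$, and Theorem \ref{split} applies.
\end{proof}

\noindent\textbf{Remark 1:} On a steady soliton with bounded curvature, $\langle X,\dot c\rangle$ changes at a bounded rate along unit speed geodesics. So $X$ is complete, and the canonical form is a steady breather. In particular, every weakly PIC2 steady soliton with bounded curvature is gradient.

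\section{Construction of the eternal solutions}

We start the flow from a circle of radius about one over a very large truncated cone. The faces of the cone will move inward with the speed of the cigar, and the top face will disappear. The eternal solution is what one sees at that event.

Fix $n\geq3$ and $\beta\in(0,\pi/4]$. The constants $c,C>0$ depend only on $n$ and $\beta$. For $(\xi,z)\in\R^{n-2}\times\R$ let
\[
\varrho(\xi,z)=\min\{2-z,\ \ 2-|\xi|\sin\beta-z\cos\beta,\ \ 100+z\},\qquad\Omega_s=\{\varrho\geq2s\}.
\]
The function $\varrho$ is concave and $1$-Lipschitz, and on $\Omega_0$ it is the distance to the boundary. For $s<1$ the top face of $\Omega_s$ is a disc of radius $2(1-s)\tan\frac\beta2$. For $s\in[1,2]$ the body $\Omega_s$ is a cone.

The cigar is isometric to the graph of a smooth, convex, radial function $\Phi$ on the open unit disc, where $|w|=\tanh r$ and $\Phi(w)=\int_0^r(1-\cosh^{-4}\tau)^{1/2}d\tau$. For large $\lambda$, let $\rho$ be the convolution of $\lambda\varrho(\cdot/\lambda)$ with a radial mollifier supported in the unit ball. Then
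\[
M=M_\lambda:=\{(v,w)\in\R^{n-1}\times\R^2:\ |w|<1,\ \Phi(w)=\rho(v)\}
\]
is a smooth, closed, convex hypersurface. Let $g(t)$ be the Ricci flow starting from the induced metric. It has $\Rm\geq0$, so distances do not increase. It is invariant under the group $O(n-2)\times O(2)$, which acts on $\xi$ and $w$.

Let $\Gamma=\{w=0\}$, and let $B=\{w_2=0,\ w_1\geq0\}$, which is isometric to $M/O(2)$. Both $\Gamma=\partial B$ and $B$ are totally geodesic, and
\[
g=g_B+u^2d\theta^2,\qquad |\nabla u|=1\text{ on }\Gamma,\qquad\Box\log u=0\text{ off }\Gamma .
\]
For a unit vector $X$ tangent to $B$ we have $\sec(X,\partial_\theta)=-\nabla^2u(X,X)/u$, so $u$ is concave on $B$. The function $D_t=d_t(\cdot,\Gamma)$ is also concave on $B$ \cite[Theorem 1.10]{CG}. At a point of $\Gamma$, let $\mu\geq 0$ be the sum of $\sec(e,e')$ as $e$ and $e'$ run over orthonormal bases of the tangent and normal spaces of $\Gamma$. Let $p$ be the point of $\Gamma$ with $\xi=0$ and $z>0$.

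For $x=(v,w)\in M$ put $\bar x=v/\lambda$. Lifting straight segments to $M$ shows that
\begin{equation}\label{initial}
d_0(x,y)=\lambda|\bar x-\bar y|+O(1),\qquad D_0(x)=\lambda\varrho(\bar x)+O(1).
\end{equation}

We first show that the circles keep their size away from $\Gamma$, however long the flow runs.

\begin{lemma}\label{circle}
As long as the flow exists, the following hold.
\begin{enumerate}
\item[(a)] $u<1$ and $|\nabla u|\leq1-u^2$. Consequently $R\geq4+2\mu$ on $\Gamma$.
\item[(b)] $1-u^2\leq C/(1+D_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is an estimate of Modica type. The smooth function $u^2$ satisfies $\Box u^2=-4|\nabla u|^2$, so $u<1$ persists. Put $\psi=\operatorname{artanh}u$ and $P=|\nabla\psi|^2$. At $t=0$, the function $\psi$ is the coordinate $r$ of the cigar, and $P\leq1$ because $|\nabla\rho|\leq1$. On $\Gamma$ we always have $P=1$.

Off $\Gamma$ we have $\Box\psi=-2P\coth2\psi$. The component of $\nabla^2\psi$ along the circle is $\langle\nabla\log u,\nabla\psi\rangle=2P/\sinh2\psi$. The Bochner formula gives
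\[
\Box P=\frac{8P^2}{\sinh^22\psi}-4\coth2\psi\,\langle\nabla\psi,\nabla P\rangle-2|\nabla^2\psi|^2\leq-4\coth2\psi\,\langle\nabla\psi,\nabla P\rangle .
\]
Hence $P\leq1$. Along a geodesic normal to $\Gamma$ this gives $u\leq\tanh r$. Comparing the cubic terms at $r=0$, we see that the normal plane of $\Gamma$ has sectional curvature at least $2$. Thus $R\geq4+2\mu$.

(b) At $t=0$ the claim holds, because $\psi\geq\rho\geq D_0-C$. Concavity of $u$ gives $|\nabla u|\leq\min\{1,1/D_t\}$. Along a shortest geodesic $\gamma$ from $\Gamma$ to a point,
\[
\int_\gamma\Ric(\dot\gamma,\dot\gamma)\geq-\int_\gamma\frac{u''}{u}\geq-\int_\gamma u''\geq1-\frac1{D_t}.
\]
So $\partial_tD_t\leq-\frac12$ almost everywhere on $\{D_t\geq2\}$, and $\partial_tD_t\leq0$ elsewhere.

Fix $(x,t)$. We may assume that $d:=D_t(x)$ is larger than a dimensional constant. Let $\nu_\sigma$ be the conjugate heat kernel measure based at $(x,t)$, taken at time $t-\sigma$, and put $m(\sigma)=\int D_{t-\sigma}\,d\nu_\sigma$. Integration by parts and (F5) give
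\[
m'(\sigma)\geq\tfrac12\nu_\sigma\{D_{t-\sigma}\geq2\}-\sqrt{n/2\sigma}.
\]
As long as $m\geq\frac d2+\frac\sigma8$, (F5) also gives
\begin{equation}\label{conc}
\nu_\sigma\{D_{t-\sigma}\leq m/2\}\leq e^{-m^2/16\sigma}\leq e^{-d/128-\sigma/1024}\leq\tfrac12 .
\end{equation}
On such an interval we obtain $m\geq d+\frac\sigma4-\sqrt{2n\sigma}\geq d+\frac\sigma8-4n>\frac d2+\frac\sigma8$. By continuity, this bound and (\ref{conc}) hold for all $\sigma\in(0,t]$. Finally,
\begin{align*}
1-u^2(x,t)&=\int(1-u^2)\,d\nu_t+4\int_0^t\!\!\int|\nabla u|^2\,d\nu_\sigma\,d\sigma\\
&\leq\frac Cd+4\int_0^\infty\Big(\frac{4}{(d/2+\sigma/8)^2}+e^{-d/128-\sigma/1024}\Big)d\sigma\leq\frac Cd.\qedhere
\end{align*}
\end{proof}

Let $T_\lambda$ be the supremum of the times $T\leq2\lambda$ such that the flow exists on $[0,T]$ and satisfies there
\begin{equation}\label{boot}
\Vol(B,g(t))\geq\tfrac12\Vol(\Omega_2)\lambda^{n-1},\qquad\max D_t\geq\lambda .
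\end{equation}
Both inequalities are strict at $t=0$ for large $\lambda$. The diameter is at most $C\lambda$. By the concavity of $D_t$, for $t<T_\lambda$ and $r\leq\lambda$,
\begin{equation}\label{deep}
\text{every point is within distance $Cr$ of a point with $D_t\geq r$.}
\end{equation}
The Bishop--Gromov inequality on the double of $B$ shows that balls in $B$ of radius $r\leq\lambda$ have volume at least $cr^{n-1}$. By (\ref{deep}) and Lemma \ref{circle}(b), every point of $M$ is within distance $C$ of a unit ball on which $u\geq\frac12$. Hence all unit balls of $M$ have volume at least $c$, and (F1) gives
\begin{equation}\label{curv}
|\Rm|\leq C(1+t^{-1}),\qquad \partial_td_t\geq-C(1+t^{-1/2}).
\end{equation}
In particular the flow extends past $T_\lambda$, and these estimates hold on $(0,T_\lambda]$.

By a \emph{limit} we mean a smooth pointed limit \cite{Hc} of flows $(M_{\lambda_i},g(t_i+t),x_i)$ with $t_i\to\infty$ and $t_i\leq T_{\lambda_i}$. Every such sequence has a subsequential limit, which is a complete ancient solution with bounded curvature and $\Rm\geq 0$. The $O(2)$-actions converge, and so do their fixed sets. Thus $u$, $D_t$, Lemma \ref{circle} and (\ref{deep}) pass to the limit.

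\begin{lemma}\label{limits}
Let $(M_\infty,g_\infty(t),x_\infty)$ be a limit.
\begin{enumerate}
\item[(a)] If $D_{t_i}(x_i)\to\infty$, then the limit is flat.
\item[(b)] If $x_i\in\Gamma$ and $\mu(x_\infty,0)=0$, then the universal cover of $(M_\infty,g_\infty(0))$ is $\R^{n-2}\times(\R^2,dr^2+\tanh^2r\,d\theta^2)$, and $x_\infty$ lifts to a point with $r=0$. In particular $R(\cdot,0)\leq4$.
\item[(c)] If $x_i=p$ and $\mu(x_\infty,0)>0$, then $g_\infty(0)$ has positive curvature operator.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{circle}(b), $u\equiv1$ in the limit. So the limit is a product $B_\infty\times S^1$. The factor $B_\infty$ is an ancient solution whose balls have volume at least $cr^{n-1}$, and (F2) applies.

(b) The $2$-forms $e\wedge e'$, with $e$ tangent and $e'$ normal to $\Gamma$, lie in the kernel of $\Rm$ at $x_\infty$. By (F4), the universal cover splits as $N^{n-2}\times\Sigma^2$. The rotation field vanishes at $x_\infty$ and rotates only $T\Sigma$, so it is a rotation field of $\Sigma$. Therefore $u$ and $D_0$ are functions on $\Sigma$, and $D_0$ is unbounded by (\ref{deep}). By (a), the curvature tends to zero uniformly as $D_0\to\infty$, so $N$ is flat. The surface $\Sigma$ is noncompact and $u\to1$ at its infinity, so it is not flat. By (F3) it is a cigar, and $u\to1$ fixes the scale.

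(c) The group $O(n-2)\times O(2)$ fixes $x_\infty$ and preserves the holonomy algebra
\[
\mathfrak h\subset\mathfrak{so}(n)=\mathfrak{so}(n-2)\oplus\mathfrak{so}(2)\oplus(\R^{n-2}\otimes\R^2).
\]
The last summand is irreducible, and it is the $(-1)$-eigenspace of the element $(I,-I)$. Since $\mu>0$, the algebra $\mathfrak h$ contains this summand, which generates $\mathfrak{so}(n)$. By (F4), $\Rm>0$ everywhere.
\end{proof}

For almost every $t$, the derivatives $-\partial_td_t(x,y)$ and $-\partial_tD_t(x)$ equal $I(\gamma):=\int_\gamma\Ric(\dot\gamma,\dot\gamma)$, where $\gamma$ is any corresponding shortest unit speed geodesic.

\begin{lemma}\label{rates}
For every $\varepsilon>0$ there are $\delta>0$ and $\Lambda<\infty$ with the following property. Let $t\in[\Lambda,T_\lambda]$, and let $\gamma$ be a shortest $g(t)$-geodesic from $y$ to $x$, where $D_t(x)\geq\Lambda$.
\begin{enumerate}
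\item[(a)] If $D_t(y)\geq\Lambda$, then $I(\gamma)\leq\varepsilon$.
\item[(b)] If $y\in\Gamma$ and $R(y,t)\leq4+\delta$, then $I(\gamma)\leq2+\varepsilon$.
\item[(c)] If $y$ is a point of $\Gamma$ nearest to $x$, then $|I(\gamma)-2|\leq\varepsilon$ and $R(y,t)\leq4+\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the assertions fails along a sequence with $\Lambda\to\infty$ and $\delta\to0$. Fix $\ell>0$. By the second variation of length and $\Ric\geq0$, the part of $\gamma$ at distance at least $\ell$ from both ends contributes at most $2(n-1)/\ell$ to $I(\gamma)$. By Lemma \ref{limits}(a), the part within distance $\ell$ of an endpoint with $D_t\geq\Lambda$ contributes $o(1)$. For large $\ell$ this settles (a).

In the other two cases, $\mu=0$ at the base point of the limit based at $y$. In case (b) this follows from Lemma \ref{circle}(a). In case (c), let $e$ be a unit vector tangent to $\Gamma$ at $y$, extended parallel along $\gamma$. Since $\Gamma$ is totally geodesic, the second variation gives
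\[
\int_0^{|\gamma|}(1-r/|\gamma|)^2\sec(\dot\gamma,e)\,dr\leq1/|\gamma| .
\]
So $\sec(\dot\gamma,e)=0$ in the limit, and $\mu=0$ by $O(2)$-invariance.

Thus Lemma \ref{limits}(b) describes the limit, and $R(y,t)\to4$. The limit of $\gamma$ projects to a radial geodesic of the cigar with some speed $\kappa\leq1$, and $\kappa=1$ in case (c). Its initial segment of length $\ell$ contributes $2\kappa\tanh(\kappa\ell)$. For large $\ell$ we obtain a contradiction.
\end{proof}

We can now describe the flow at the scale $\lambda$. From here on, $o(1)$ refers to $\lambda\to\infty$ and is uniform in the points and in $s$.

\begin{lemma}\label{macro}
For large $\lambda$ we have $T_\lambda=2\lambda$. For $s\in[0,2]$ there are maps $\pi_s:M\to\Omega_s$, with $\pi_s(x)=\bar x$ whenever $\bar x\in\Omega_s$, such that
\begin{align}
\lambda^{-1}D_{s\lambda}(x)&=\max\{\varrho(\bar x)-2s,0\}+o(1),\label{m1}\\
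\lambda^{-1}d_{s\lambda}(x,y)&=|\pi_s(x)-\pi_s(y)|+o(1).\label{m2}
\end{align}
For each $s\in(0,2]$, the point $\pi_s(p)$ tends to the highest point $v_s$ of $\Omega_s$ on the $z$-axis.
\end{lemma}

\begin{proof}
We first work with $s\leq T_\lambda/\lambda$. By (\ref{curv}), distances change by a bounded amount during $[0,\Lambda]$. After that, $D_t(x)$ decreases at a rate within $\varepsilon$ of $2$ until it reaches $\Lambda$, and then it stays at most $\Lambda$. Together with (\ref{initial}), this proves (\ref{m1}).

Fix $\eta>0$. If $\bar x,\bar y\in\Omega_{s+\eta}$, then Lemma \ref{rates}(a) applies throughout $[\Lambda,s\lambda]$. So $d_{s\lambda}(x,y)=\lambda|\bar x-\bar y|+o(\lambda)$. Every point of $\Omega_s$ is within $C\eta$ of $\Omega_{s+\eta}$, and distances do not increase. Letting $\eta\to0$ extends the formula to all $\bar x,\bar y\in\Omega_s$. By (\ref{deep}) and (\ref{m1}), every $x\in M$ is within distance $o(\lambda)$ of some $x'$ with $\bar x'\in\Omega_s$. Put $\pi_s(x)=\bar x'$, taking $x'=x$ when possible. This proves (\ref{m2}).

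Consequently $(B,\lambda^{-2}g(s\lambda))$ is $o(1)$-close to $\Omega_s$ in the Gromov--Hausdorff distance. Both are $(n-1)$-dimensional Alexandrov spaces of nonnegative curvature, so their volumes differ by $o(1)$ \cite[10.8]{BGP}. Also $\varrho(0,-50)>30$. Hence both inequalities in (\ref{boot}) are strict at $t=T_\lambda$, and $T_\lambda=2\lambda$.

By symmetry, $B\cap\{\xi=0\}$ is a geodesic starting at $p$. Its length is at most $C\lambda$. It passes first through a point $x$ with $\bar x=v_s$, and then through a point $y$ with $\bar y=(0,-50)$. By (\ref{m1}), $D_{s\lambda}(x)=o(\lambda)$ and $D_{s\lambda}(y)\geq\lambda$. Concavity of $D_{s\lambda}$ along this geodesic gives $d_{s\lambda}(p,x)=o(\lambda)$.
\end{proof}

A corner of $\Omega_s$ moves faster than a face. The next lemma converts this into a lower bound for the curvature at a fixed point of $M$.

\begin{lemma}\label{corner}
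There is $\delta=\delta(n,\beta)>0$ with the following property. Let either $a\in(0,1)$ and $v$ be a point on the rim of the top face of $\Omega_a$, or $a=1$ and $v=0$. Let $q=q_\lambda\in\Gamma$ satisfy $\pi_a(q)\to v$. Then for every $h\in(0,1)$ and all sufficiently large $\lambda$,
\[
R(q,s\lambda)\geq(4+\delta)\frac as\qquad\text{for all }s\in[a+h,2].
\]
\end{lemma}

\begin{proof}
Define $\varepsilon>0$ by $2+2\varepsilon=2/\cos\frac\beta2$, and let $\delta$ be given by Lemma \ref{rates}. Since $tR(q,t)$ is nondecreasing, it suffices to show, for each small $h$ and all large $\lambda$, that $R(q,\cdot)>4+\delta$ somewhere in $[a\lambda,(a+h)\lambda]$. Suppose this fails along a sequence $\lambda\to\infty$.

There are unit vectors $n_1,n_2$ with $\langle v,n_j\rangle=2-2a$ and $\langle\cdot,n_j\rangle\leq2-2s$ on $\Omega_s$. If $a<1$, they are the normals of the top and of the side at $v$, which make the angle $\beta$. If $a=1$, they are two opposite side normals, which make the angle $2\beta$. Let $e$ be their unit bisector. Fix $\vartheta>0$ so small that $v-\vartheta e$ is an interior point of $\Omega_a$. For small $h$ it is also an interior point of $\Omega_{a+h}$. Choose $x\in M$ with $\bar x=v-\vartheta e$, and put $v'=\pi_{a+h}(q)$. By Lemma \ref{rates}(b) and Lemma \ref{macro},
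\begin{equation}\label{low}
|v'-\bar x|\geq\vartheta-(2+\varepsilon)h+o(1).
\end{equation}

On the other hand, $v'\in\Omega_{a+h}$ gives $\langle v'-v,e\rangle\leq-(2+2\varepsilon)h$. The point $v$ is within $Ch$ of $\Omega_{a+h}$, and distances do not increase, so $|v'-v|\leq Ch+o(1)$. Therefore
\[
|v'-\bar x|\leq\vartheta+\langle v'-v,e\rangle+\frac{|v'-v|^2}{2\vartheta}\leq\vartheta-(2+2\varepsilon)h+\frac{Ch^2}{\vartheta}+o(1).
\]
For small $h$ this contradicts (\ref{low}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
\emph{The collision.} Let $\delta$ be given by Lemma \ref{corner}. There is $c_0>0$ such that, for large $\lambda$ and $t\in[\lambda,2\lambda]$,
\begin{equation}\label{attract}
R(p,t)\geq4+\tfrac\delta2\quad\Longrightarrow\quad\Ric\geq c_0g\ \text{ on }B_{g(t)}(p,1).
\end{equation}
Otherwise some limit based at $p$ would have $R>4$ at its base point without having positive Ricci curvature. This is excluded by Lemma \ref{limits}(b) and (c).

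Choose $\eta>0$ so small that $a=1-\eta$ and $b=1+\eta+\eta/c_0$ satisfy
\[
b<2,\qquad(4+\delta)\frac ab\geq4+\frac\delta2 .
\]
Let $v$ be a point on the rim of the top face of $\Omega_a$. By Lemma \ref{macro} there are points $q\in\Gamma$ with $\pi_a(q)\to v$, and for large $\lambda$
\[
d_{a\lambda}(p,q)=\big(2\eta\tan\tfrac\beta2+o(1)\big)\lambda<\eta\lambda .
\]
Lemma \ref{corner}, applied to $p$ and the vertex of $\Omega_1$, gives $R(p,t)\geq4+\frac\delta2$ for $t\in[(1+\eta)\lambda,b\lambda]$. On this interval, by (\ref{attract}), $d_t(p,q)$ decreases at a rate of at least $c_0$ as long as it exceeds $1$. So there is a first time $t_\lambda\in[a\lambda,b\lambda]$ with $d_{t_\lambda}(p,q)=1$. By (\ref{curv}), $t_\lambda\geq(a+2h)\lambda$ for some $h>0$ independent of $\lambda$.

\emph{The eternal solution.} Let $(M_\infty,g_\infty(t),p)$ be a subsequential limit of $(M_\lambda,g(t_\lambda+t),p)$. Since $b<2$, we may take it to be defined for all $t\in\R$. It is complete, noncompact and $O(n-2)\times O(2)$-invariant, and its curvature is uniformly bounded. The points $q$ subconverge to a point $q\in\Gamma_\infty$ with $d_0(p,q)=1$, where $\Gamma_\infty$ is the limit of $\Gamma$. Lemma \ref{corner}, applied to $q$, gives
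\begin{equation}\label{key}
R(q,t)\geq4+\tfrac\delta2\qquad\text{for all }t\in\R .
\end{equation}
By Lemma \ref{limits}(b) and (c), applied at each time, the curvature operator is positive. Hence $M_\infty$ is diffeomorphic to $\R^n$ \cite{CG}.

By (\ref{deep}) and Lemma \ref{rates}(c), there is a point of $\Gamma$, at a bounded distance from $p$, where $R(\cdot,t_\lambda)\leq4+\frac\delta4$. Therefore
\begin{equation}\label{face}
R(y,0)\leq4+\tfrac\delta4\qquad\text{for some }y\in\Gamma_\infty .
\end{equation}

\emph{It is not a soliton.} Suppose that some time slice of $g_\infty$ is a steady soliton, or that $g_\infty$ is a steady breather on some interval. By Theorem \ref{A}, Remark 1 and uniqueness \cite{CZhu,K1}, we have $g_\infty(t)=\phi_t^*g_\infty(0)$, where $\phi_t$ is the flow of $\nabla f$ and $\nabla^2f=-\Ric<0$.

Since $\Ric>0$, there are no nonzero parallel vector fields. So $\nabla f$ is uniquely determined, and it is invariant under $O(n-2)\times O(2)$. It is therefore tangent to $\Gamma_\infty$, and it vanishes at $p$. As $f$ is strictly concave, every flow line converges to $p$ as $t\to\infty$. In particular, every flow line in $\Gamma_\infty\setminus\{p\}$ crosses all sufficiently small geodesic spheres of $\Gamma_\infty$ about $p$. The group $O(n-2)$ acts transitively on each of these spheres.

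It follows that every point of $\Gamma_\infty\setminus\{p\}$ is the image under an isometry of some $\phi_t(q)$. But $R(\phi_t(q),0)=R(q,t)$. So (\ref{key}) and continuity give $R(\cdot,0)\geq4+\frac\delta2$ on all of $\Gamma_\infty$. This contradicts (\ref{face}).

\emph{Infinitely many examples.} Let $B_\infty=M_\infty/O(2)$, and let $\mathcal A$ be its asymptotic volume ratio at $t=0$, in dimension $n-1$. The orbits have length at most $2\pi$, so $M_\infty$ and $B_\infty$ have the same asymptotic cone. This cone determines $\mathcal A$, and it is unchanged by scaling or by a time translation, because distances change at a bounded rate. The double of $B_\infty$ is complete and positively curved, so $\mathcal A<\frac12$.

Let $\mathcal A_\beta$ be the fraction of the unit ball occupied by the cone $\{|\xi|\sin\beta+z\cos\beta\leq0\}$. For each $s$, the body $\Omega_s$ contains the translate of this part of the ball with vertex $v_s$. By Lemma \ref{macro}, volume convergence and the Bishop--Gromov inequality, $\mathcal A\geq\mathcal A_\beta$. Since $\mathcal A_\beta\to\frac12$ as $\beta\to0$, infinitely many values of $\mathcal A$ occur.
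\end{proof}

\noindent\textbf{Remark 2:} By Theorem \ref{ham}, the scalar curvature of these solutions does not attain its supremum. Their circles have bounded length, so they are collapsed at large scales, in agreement with \cite{B2}.

\begin{thebibliography}{99}
\small
\bibitem{BBLL} T. Bourni, T. Buttsworth, R. Lafuente, and M. Langford. Ancient Ricci flows of bounded girth. Preprint, 2023.
\bibitem{BLT} T. Bourni, M. Langford, and G. Tinaglia. Ancient mean curvature flows out of polytopes. \emph{Geom. Topol.}, 26, 2022.
\bibitem{B1} S. Brendle. A generalization of Hamilton's differential Harnack inequality for the Ricci flow. \emph{J. Differential Geom.}, 82, 2009.
\bibitem{B2} S. Brendle. Ancient solutions to the Ricci flow in dimension 3. \emph{Acta Math.}, 225, 2020.
\bibitem{BGP} Yu. Burago, M. Gromov, and G. Perelman. A. D. Alexandrov spaces with curvature bounded below. \emph{Russian Math. Surveys}, 47, 1992.
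\bibitem{CG} J. Cheeger and D. Gromoll. On the structure of complete manifolds of nonnegative curvature. \emph{Ann. of Math.}, 96, 1972.
\bibitem{CZhu} B.-L. Chen and X.-P. Zhu. Uniqueness of the Ricci flow on complete noncompact manifolds. \emph{J. Differential Geom.}, 74, 2006.
\bibitem{LC} L. Chen. Asymptotic profiles and non-trivial breathers in K\"ahler--Ricci flow. arXiv:2606.08837.
\bibitem{CZ1} L. Cheng and Y. Zhang. Perelman-type no breather theorem for noncompact Ricci flows. arXiv:2011.14973.
\bibitem{CZ2} L. Cheng and Y. Zhang. A no expanding breather theorem for noncompact Ricci flows. arXiv:2104.02834.
\bibitem{Chu} S.-C. Chu. Type II ancient solutions to the Ricci flow on surfaces. \emph{Comm. Anal. Geom.}, 15, 2007.
\bibitem{DS} P. Daskalopoulos and N. Sesum. Eternal solutions to the Ricci flow on $\R^2$. \emph{Int. Math. Res. Not.}, 2006.
\bibitem{H4} R. Hamilton. Four-manifolds with positive curvature operator. \emph{J. Differential Geom.}, 24, 1986.
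\bibitem{Hh} R. Hamilton. The Harnack estimate for the Ricci flow. \emph{J. Differential Geom.}, 37, 1993.
\bibitem{He} R. Hamilton. Eternal solutions to the Ricci flow. \emph{J. Differential Geom.}, 38, 1993.
\bibitem{Hc} R. Hamilton. A compactness property for solutions of the Ricci flow. \emph{Amer. J. Math.}, 117, 1995.
\bibitem{Hf} R. Hamilton. The formation of singularities in the Ricci flow. \emph{Surveys in Differential Geometry}, II, 1995.
\bibitem{HN} H.-J. Hein and A. Naber. New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow. \emph{Comm. Pure Appl. Math.}, 67, 2014.
\bibitem{K1} B. Kotschwar. Backwards uniqueness for the Ricci flow. \emph{Int. Math. Res. Not.}, 2010.
\bibitem{K2} B. Kotschwar. Ricci flow and the holonomy group. \emph{J. Reine Angew. Math.}, 690, 2014.
\bibitem{Lai} Y. Lai. A family of 3D steady gradient solitons that are flying wings. \emph{J. Differential Geom.}, 126, 2024.
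\bibitem{Lo} J. Lott. Optimal transport and Perelman's reduced volume. \emph{Calc. Var. Partial Differential Equations}, 36, 2009.
\bibitem{LZ} P. Lu and Y. Zheng. New proofs of Perelman's theorem on shrinking breathers in Ricci flow. \emph{J. Geom. Anal.}, 28, 2018.
\bibitem{P} G. Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.
\bibitem{T} P. Topping. Nontrivial breathers for Ricci flow. arXiv:2107.14676.
\bibitem{QZ} Q. S. Zhang. A no breathers theorem for some noncompact Ricci flows. \emph{Asian J. Math.}, 18, 2014.
\bibitem{Z} Y. Zhang. A note on Perelman's no shrinking breather theorem. arXiv:1803.03660.
\end{thebibliography}

\end{document}
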